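\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\N}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\title[Gamma and Dubrovin conjectures for rank two bundles]{The Gamma and Dubrovin conjectures for the moduli space of rank two bundles on a curve}
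\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Stokes structure of the quantum connection of the moduli space of stable rank two bundles with fixed odd determinant on a curve of any genus $g\ge2$. This proves, for these Fano manifolds, Gamma conjecture~I and the Dubrovin type conjecture of Sanda and Shamoto. The proof rests on a recursion on the genus, which expresses Givental's $J$-function through Mathieu functions.
\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth complex projective curve $\Sigma$ of genus $g\ge2$. Write $\N_g$ for the moduli space of stable rank two bundles on $\Sigma$ with a fixed determinant of odd degree. It is a Fano manifold of dimension $3g-3$. Its Picard group has an ample generator $\theta$, and $c_1(\N_g)=2\alpha$ with $\alpha=c_1(\theta)$. We compare three structures on $H^*(\N_g)$ (with complex coefficients, odd classes included).

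\begin{itemize}
\item The \emph{quantum connection} is the equation $t\,ds/dt=(\mu-t\,c_1*)s$. Here $*$ is the quantum product at $q=1$, and $\mu=\frac12(p-3g+3)$ on $H^p$. Let $\cS$ be its space of solutions on the universal cover of $\CC^*$. The \emph{rate} of $s\in\cS$ in the direction $\vartheta$ is $\lim_{R\to\infty}R^{-1}\log|s(Re^{i\vartheta})|$. The solutions of rate at most $c$ form a subspace $\cS^\vartheta_{\le c}$. Its dimension is the number of eigenvalues $\lambda$ of $c_1*$, with multiplicity, such that $-\re(\lambda e^{i\vartheta})\le c$. These subspaces make up the Stokes filtration.

\item The \emph{Gamma class} is $\hG=\prod\Gamma(1+\delta_i)$, where the $\delta_i$ are the Chern roots of $T\N_g$. It gives an isomorphism $\Psi:H^*(\N_g)\to\cS$, normalized at $t=0$ by
$$\Psi(a)=t^\mu\,(1+O(t^2))\,t^{-c_1}\bigl(\hG\cup(2\pi i)^{\deg/2}a\bigr).$$

\item The \emph{derived category} $D^b(\N_g)$. An admissible subcategory $\cA$ determines a subspace $H(\cA)\subset H^*(\N_g)$, the image of the map induced by its projection functor. Let $\cE$ be the universal bundle with $\det\cE_p=\theta$ for $p\in\Sigma$, and let $\cE^{\boxtimes k}$ be its tensor bundle of rank $2^k$ on $\Sym^k\Sigma\times\N_g$. For $j\equiv k\pmod 2$, let $\cD_{j,k}$ be the image of the Fourier--Mukai functor with kernel $\cE^{\boxtimes k}\otimes\theta^{(j-k)/2}$.
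\end{itemize}

The following decompositions are known.

\begin{thm}\label{thm:known}
{\rm(a) (Mu\~noz \cite{Mu1,Mu2,Mu3}; see \cite[proposition 3.2]{BGM1}.)} The eigenvalues of $c_1*$ are
$$\lambda_{j,k}=8(g-1-k)\,i^{-j},\qquad 0\le k\le g-1,\quad j\equiv k\pmod 2,$$
and $\lambda_{j,k}$ has multiplicity $\dim H^*(\Sym^k\Sigma)$.

{\rm(b) (Tevelev and Torres \cite{TT}, Tevelev \cite{Te}.)} For some integer $j_0$ there is a semiorthogonal decomposition $D^b(\N_g)=\langle\cM_{j_0},\dots,\cM_{j_0+3}\rangle$. Each $\cM_j$ decomposes into the blocks $\cD_{j,k}\simeq D^b(\Sym^k\Sigma)$ with $0\le k\le g-2$ and $k\equiv j$, together with $\cD_{j,g-1}\simeq D^b(\Sym^{g-1}\Sigma)$ for one value of $j$.
\end{thm}

Two conjectures on Fano manifolds predict that $\Psi$ links these decompositions. For $\N_g$ they read as follows.

\begin{conj}\label{conj:main}
{\rm(a) (Gamma conjecture I \cite{GGI}.)} The line $\cS^0_{\le-8(g-1)}$ is spanned by $\Psi(1)$.

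{\rm(b) (Dubrovin type conjecture \cite{SS}.)} There are a direction $\vartheta$, for which the numbers $c_\lambda=-\re(\lambda e^{i\vartheta})$ are distinct, and a semiorthogonal decomposition of $D^b(\N_g)$ into categories $\cA_\lambda$, indexed by the eigenvalues, such that
$$\Psi(H(\cA_\lambda))=\cS^\vartheta_{\le c_\lambda}\cap\cS^{\vartheta-\pi}_{\le-c_\lambda}.$$
\end{conj}

The manifold $\N_2$ is an intersection of two quadrics, and both parts are known for it \cite{GZ,GI,SS}. Gamma conjecture~I also holds for flag manifolds \cite{Ch}, but it fails for some Fano manifolds \cite{GH}. Belmans, Galkin and Mukhopadhyay used the agreement between the two lists of theorem~\ref{thm:known} as evidence for its part (b) \cite{BGM1}. They also computed the quantum period of $\N_g$, which is the degree zero component of the $J$-function \cite{BGM2}. To my knowledge neither part of conjecture~\ref{conj:main} was known for any $g\ge3$. We prove both.

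\begin{thm}\label{thm:main}
Let $g\ge2$, $0\le k\le g-2$ and $j\equiv k\pmod2$. Then
$$\cS^{j\pi/2}_{\le-8(g-1-k)}=\bigoplus_{k'\le k,\ k'\equiv k}\Psi\bigl(H(\cD_{j,k'})\bigr).$$
Conjecture~\ref{conj:main} holds, with $\cA_\lambda\simeq D^b(\Sym^k\Sigma)$ for $|\lambda|=8(g-1-k)$, $0\le k\le g-1$.
\end{thm}

One step of the proof resembles the method of Mu\~noz \cite{Mu1}, who credits part of it to Siebert and Tian. He determines a deformation of $H^*(\N_g)$ without counting instantons. The deformed relations must satisfy a recursion on the genus, and the few constants left free are fixed by data already known. The ring alone does not determine the Stokes structure, so we work with the $J$-function. A difference equation determines it up to constants, and comparison with the previous genus fixes them (theorem~\ref{thm:rec}). We then solve the recursion with Mathieu functions and read off the rates.

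Several ideas are borrowed. Proposition~\ref{prop:diff} is a discrete Dyson--Schwinger equation in the manner of Nekrasov \cite{Ne}. The appearance of the Mathieu operator is suggested by the work of Nekrasov and Shatashvili \cite{NS}. The product over handles in theorem~\ref{thm:rec} parallels the field theory for the quantum period in \cite{BGM3}.

\section{The ring $H^*(\N_g)$ and the Gamma class}

We recall some facts from \cite{KN,ST,Th,Za}. Write
$$\boldsymbol\beta=-c_2(\operatorname{End}\cE)=\beta-4\psi-2\alpha[\Sigma],\qquad\psi^2=\gamma[\Sigma].$$
Let $\psi_1,\dots,\psi_{2g}\in H^3(\N_g)$ be the components of $\psi$ in a symplectic basis. The classes $\alpha,\beta,\psi_i$ generate $H^*(\N_g)$. The part $H_I^*(\N_g)$ invariant under the symplectic group is generated by $\alpha,\beta,\gamma$.

Put $b=\sqrt\beta$. For an odd series $A(b)$ and an even series $B(b)$ with $B(0)=A'(0)$, define
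$$\langle A,B\rangle=\alpha\,\frac Ab+\frac{2\gamma}\beta\Bigl(\frac Ab-B\Bigr)\in H_I^*(\N_g).$$
Thaddeus' intersection numbers, in Zagier's form, say that for $\phi$ even and $A'(0)\ne0$,
\begin{equation}\label{eq:Z}
\int_{\N_g}\phi(b)\,e^{\langle A,B\rangle}=(-4)^{g-1}\Res_{b=0}\frac{\phi\,B^g}{b^{2g-2}\sinh A}\,db .
\end{equation}

The quantum connection is deformation invariant, so to study it we may take $\Sigma$ hyperelliptic. Put $r=g-1$. By \cite{DR}, $\N_g$ is the zero locus of a regular section of $(\Sym^2S^*)^{\oplus2}$ on $\mathrm{Gr}(r,2g+2)$, where $S$ is the tautological bundle. By \cite{ST}, the Chern classes of $S^*$ obey the recursion which underlies \cite{Mu1},
$$(n+1)c_{n+1}=\alpha c_n+n\beta c_{n-1}+2\gamma c_{n-2}.$$
For the Chern roots $x_1,\dots,x_r$ of $S^*$ and $n\ge1$, this means
\begin{equation}\label{eq:power}
\sum x_i=\alpha,\qquad\sum x_i^{2n}=-\beta^n,\qquad\sum x_i^{2n+1}=\alpha\beta^n+2\gamma\beta^{n-1}.
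\end{equation}
Two consequences are immediate. The first is
\begin{equation}\label{eq:M}
(s^2-b^2)\prod_i(s^2-x_i^2)=s^{2g}.
\end{equation}
The second is that, for an invertible power series $\Phi(x)$ with coefficients in $\CC[[\beta]]$,
\begin{equation}\label{eq:prod}
\prod_i\Phi(x_i)=\frac{\Phi(0)^g}{\sqrt{\Phi(b)\Phi(-b)}}\exp\Bigl\langle\frac12\log\frac{\Phi(b)}{\Phi(-b)},\frac{\Phi'(0)}{\Phi(0)}\Bigr\rangle .
\end{equation}

We abbreviate $\Gamma(y\pm m)=\Gamma(y+m)\Gamma(y-m)$, and write $a^*=(-1)^pa$ for $a\in H^{2p}$.

\begin{lem}\label{lem:gamma}
Let $\Gamma_b(x)=\Gamma(1+x)^2\,\Gamma(1+x\pm b)/\Gamma(1+2x)$. Then
$$\hG=\prod_i\Gamma_b(x_i)=\Bigl(\frac{\pi b}{\sin\pi b}\Bigr)^{g-1}e^{\langle A,B\rangle}$$
with $A,B$ independent of $g$. In particular $\hG\hG^*=(\pi b/\sin\pi b)^{2g-2}$.
\end{lem}

\begin{proof}
In $K$-theory, $T\N_g=S^*\otimes(\CC^{2g+2}-S)-2\Sym^2S^*$. By \eqref{eq:power}, $\operatorname{ch}(\CC^{2g+2}-S-S^*)=2+e^b+e^{-b}$. Hence $\operatorname{ch}T\N_g=\sum_i\bigl((2+e^b+e^{-b})e^{x_i}-e^{2x_i}\bigr)$. This gives the first equality, and \eqref{eq:prod} gives the second.
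\end{proof}

Up to constants, the K\"unneth components of $\cos(\pi\sqrt{\boldsymbol\beta})$ are
$$\tau=\cos\pi b,\qquad\tilde\psi_i=\psi_i\,\frac{\sin\pi b}{\pi b},\qquad\iota=\langle\sin\pi b,\pi\cos\pi b\rangle .$$
Let $V_k$ be the span of the monomials of degrees $k,k-2,k-4,\dots$ in these classes. The invariant quadratic expression in the $\tilde\psi_i$ is a multiple of $\omega=\langle0,\sin^2\pi b\rangle$. So $V_k$ is spanned by the translates under the symplectic group of the classes
\begin{equation}\label{eq:span}
\tilde\psi_{g-l+1}\cdots\tilde\psi_g\,\tau^{n_0}\iota^{n_1}\omega^{n_2},\qquad l+n_0+n_1+2n_2\in\{k,k-2,\dots\}.
\end{equation}

\begin{lem}\label{lem:blocks}
$(2\pi i)^{\deg/2}H(\cD_{j,k})\subset e^{\pi ij\alpha}V_k$.
\end{lem}

\begin{proof}
The bundle $\cE^{\boxtimes k}$ is obtained from $\cE\boxtimes\dots\boxtimes\cE$ on $\Sigma^k\times\N_g$ by pushing forward and taking invariants of the symmetric group. Apply the Lefschetz--Riemann--Roch formula to each permutation. It shows that every class in the image of the cohomological Fourier--Mukai map is a combination of products of K\"unneth components of the Chern characters of Adams powers of $\cE$, whose exponents add up to $k$. The $n$-th Adams power has Chern character $2e^{nc_1(\cE)/2}\cosh(n\sqrt{\boldsymbol\beta}/2)$. Here $c_1(\cE)-\alpha$ is a multiple of $[\Sigma]$, and the last factor is a polynomial of degree and parity $n$ in $\cosh(\sqrt{\boldsymbol\beta}/2)$.
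\end{proof}

\section{A recursion on the genus}

Let $L(q)=L_0(q)q^{-\alpha}$ be the solution of $q\partial_qL=-\alpha*_qL$ with $L_0$ entire and $L_0(0)=1$. The elements of $\cS$ are the functions
$$s_A(t)=t^\mu L(t^2)A,\qquad A\in H^*(\N_g).$$
Put $J_v=L(q)^{-1}v$, so that $J_1$ is the $J$-function. The operator $L$ preserves $H_I^*$. Its unitarity and homogeneity give
\begin{equation}\label{eq:unit}
\int_{\N_g}L(q)A\cup v=\pm\int_{\N_g}A^*\cup J_v
\end{equation}
for $A,v\in H_I^*$ with $v$ homogeneous. The $J_v$ with $v\in H_I^*\otimes\CC(q)$ form a differential module $\mathcal Q$ over $\CC(q)$.

For $d\in\ZZ_{\ge0}^r$ and a polynomial $M$, put $|d|=\sum d_i$ and
$$I_d=(-1)^{(r-1)|d|}\prod_{i<j}\frac{x_i+d_i-x_j-d_j}{x_i-x_j}\cdot\frac{\prod_{i\le j}\prod_{l=1}^{d_i+d_j}(x_i+x_j+l)^2}{\prod_i\prod_{l=1}^{d_i}(x_i+l)^2M(x_i+l)} .$$
We use the mirror theorem for zero loci in Grassmannians, with insertions.

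\begin{prop}[\cite{BCK,CKS,CK,We}]\label{prop:mirror}
Let $M(s)=s^{2g}$ and let $f$ be a symmetric polynomial in $r$ variables. Then $q^\alpha\sum_dq^{|d|}f(x+d)I_d=J_v$ for some $v\in H_I^*[q]$. For $f=1$ one has $v=1$.
\end{prop}

Now regard $x_1,\dots,x_r,b$ as independent variables and take
$$M(s)=\prod_{k=0}^r(s^2-m_k^2),\qquad m=(b,x_1,\dots,x_r).$$
Fix a sign $\e=\pm1$, put $q=\e t^2$, and define
$$K_r[f]=\prod_i\frac{t^{2x_i}}{\Gamma_b(x_i)}\ \sum_dq^{|d|}f(x+d)I_d,\qquad K_r=K_r[1],\qquad K_0=1 .$$
The coefficients of the series are rational functions which are regular at the origin, symmetric in $x$ and even in $b$. So they can be evaluated in $H^*(\N_g)$. By \eqref{eq:M} and lemma~\ref{lem:gamma}, for $\e=1$ the value of $\hG K_r[f]$ is the series of proposition~\ref{prop:mirror}.

It is convenient to rewrite this as a lattice sum. The reflection formula gives
\begin{equation}\label{eq:lattice}
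K_r[f]=\prod_{i<j}\frac\pi{\sin\pi(x_i-x_j)}\sum_{y\in x+\ZZ^r}f(y)\,\varpi(y),
\end{equation}
$$\varpi(y)=\bigl(\e(-1)^{r-1}\bigr)^{|y-x|}\,t^{2|y|}\prod_{i<j}(y_i-y_j)\,\frac{\prod_{i\le j}\Gamma(1+y_i+y_j)^2}{\prod_i\Gamma(1+y_i)^2\prod_{i,k}\Gamma(1+y_i\pm m_k)} ,$$
where $|y|=\sum y_i$. Introduce the difference operator
$$(T^q_xf)(x)=x^2f(x)-\frac{2q}x\bigl[(2x-1)f(x-1)+(2x+1)f(x+1)\bigr],$$
and write $T=T^q_b$.

\begin{prop}\label{prop:diff}
$T^{t^2}_{x_k}K_r=TK_r$ for $1\le k\le r$.
\end{prop}

\begin{proof}
First let $y$ and $m$ be independent. Put
$$Y(s)=\prod_i\frac{y_i+s}{y_i+1-s},\qquad\chi(s)=\frac{M(s)}{\prod_i(s^2-y_i^2)}+\frac{2q}s\bigl[(2s-1)Y(s)+(2s+1)Y(-s)\bigr].$$
Replacing $m_k$ by $m_k\mp1$ multiplies $\varpi$ by $Y(\pm m_k)$. Hence $T^q_{m_k}\varpi=(m_k^2-\chi(m_k))\varpi$.

The function $s^2-\chi(s)$ is even, bounded at infinity and regular at $0$. Its poles are $\pm y_i$ and $\pm(y_i+1)$. We have
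$$\frac{\varpi(y)}{\varpi(y-e_i)}=\frac{4q(2y_i-1)^2}{M(y_i)}\prod_{j\ne i}\frac{(y_i+y_j)^2(y_i-y_j)}{y_j+1-y_i}.$$
This identity says that the residues at $s=y_i$ of $\varpi\chi$, taken at the two points $y$ and $y-e_i$, are opposite. So with $\rho_i(y)=\varpi(y)M(y_i)/\prod_{j\ne i}(y_i^2-y_j^2)$, partial fractions give
$$T^q_{m_k}\varpi=U(y)-\sum_i\Bigl(\frac{\rho_i(y)}{m_k^2-y_i^2}-\frac{\rho_i(y+e_i)}{m_k^2-(y_i+1)^2}\Bigr),$$
where $U$ does not depend on $k$. The denominators cancel against the factor $M$ in $\rho_i$.

We may therefore set $m=(b,x)$ and sum over $y\in x+\ZZ^r$. Each power of $t$ receives finitely many terms, and the differences telescope. Thus $\sum_yT^q_{m_k}\varpi$ is independent of $k$. Finally, shifting $x_k$ by $1$ in \eqref{eq:lattice} shifts $m_k$, keeps the lattice, and produces the sign $\e$. This turns $q$ into $t^2$.
\end{proof}

The next lemma compares consecutive genera. Put $F_\infty(X)=t^{2X}\Gamma(1+2X)/\Gamma(1+X)^4$.

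\begin{lem}\label{lem:limit}
As $X=x_{r+1}\to+\infty$ there is an asymptotic expansion, coefficientwise in $q$,
$$K_{r+1}/F_\infty(X)\sim\sum_{n\ge0}X^{-n}K_r[f_n],\qquad f_0=1.$$
Each $f_n$ is a polynomial in $q$, the coefficients of $M$ and the symmetric functions of $y$.
\end{lem}

\begin{proof}
By the reflection formula, the term $(y,X+e)$ of $K_{r+1}/F_\infty(X)$ is the term $y$ of $K_r$ multiplied by
\begin{multline*}
\frac{((-1)^rq)^e}{e!}\cdot\frac{\Gamma(1+X)^4\,\Gamma(1+2X+2e)^2}{\Gamma(1+2X)\,\Gamma(1+2X+e)\,\Gamma(1+X+e)^2\prod_{k=0}^r\Gamma(1+X+e\pm m_k)}\\
\times\prod_{i=1}^r\frac{(X+e-y_i)\,\Gamma(X-y_i)\,\Gamma(1+X+e+y_i)^2}{\Gamma(1+X+y_i)} .
\end{multline*}
By Stirling's formula this is $X^{-e}$ times a series in $1/X$ with coefficients of the stated kind. For $e=0$ the series starts with $1$.
\end{proof}

Writing $F=F_\infty D$, the equation $T_x^{t^2}F=uF$ becomes
\begin{equation}\label{eq:D}
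D(x-1)=\Bigl(1-\frac u{x^2}\Bigr)D(x)-\frac{4q^2(2x+1)^2}{x^3(x+1)^3}\,D(x+1).
\end{equation}
This differs from $D(x-1)=D(x)$ by summable terms. So it has a unique solution $D(u;x)$ tending to $1$ as $x\to+\infty$ by integer steps. It is entire in $(u,q)$ and holomorphic for $\re x>-1$. It is dominated by the product of the numbers $1+|u|\,|x+n|^{-2}+O(n^{-4})$, $n\ge1$. We put $F(u;x)=F_\infty(x)D(u;x)$. As a function of $u$ it lies in the algebra $\cG$ of entire functions bounded by $ce^{c\sqrt{|u|}}$ for some $c$.

For $f=\sum f_nu^n\in\cG$ define
$$\ell(f)=\sum_nf_n\,T^n1 .$$
Each $T^n1$ is an even polynomial in $b$. On a circle $|b|\in\frac12+\ZZ$ it is bounded by $\sum_j\binom nj(c|q|)^j(j+|b|)^{2(n-j)}$. Cauchy's estimate for $\sum|f_n|u^n$ then bounds the whole series by $\sum_jc^{j+1}|q|^jj^{-2j}$. So $\ell(f)$ is entire in $(q,b)$, and it is continuous in $f$ under dominated convergence. Clearly $T\ell(f)=\ell(uf)$.

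\begin{thm}\label{thm:rec}
For all $r\ge0$,
$$K_r=\ell\bigl(F(u;x_1)\cdots F(u;x_r)\bigr).$$
Moreover, for each $n\ge0$ there is $v_n\in H_I^*[q]$ such that, in $H^*(\N_g)$ and for $\e=(-1)^j$,
$$J_{v_n}(t^2e^{\pi ij})=e^{\pi ij\alpha}\,\hG\;\ell\Bigl(u^n\prod_iF(u;x_i)\Bigr).$$
\end{thm}

\begin{proof}
The first formula holds for $r=0$. Assume it for $r$, and divide both sides of the formula for $r+1$ by $F_\infty(X)$, where $X=x_{r+1}$. Both quotients satisfy \eqref{eq:D} in $X$, with $T$ in place of $u$; for the left side this is proposition~\ref{prop:diff}. Both tend to $K_r$ as $X\to+\infty$, by lemma~\ref{lem:limit} and the inductive hypothesis. Suppose that they differ. The lowest non-zero coefficient $\delta$ of their difference, as a series in $q$, satisfies $\delta(X-1)=(1-b^2/X^2)\delta(X)$ and tends to $0$. So $\delta=0$, a contradiction.

Now insert the expansion of lemma~\ref{lem:limit} in \eqref{eq:D}. It gives $K_r[f_n]=R_n(T,q)K_r$, where $R_n$ is a polynomial with leading term $(-T)^n/n!$ in $T$. Hence $T^nK_r$ is a $\CC[q]$-combination of the $K_r[f_{n'}]$, and proposition~\ref{prop:mirror} gives $v_n$.
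\end{proof}

\section{A presentation of the $J$-function by Mathieu functions}

From now on $t>0$. Consider Mathieu's equation in a complex variable $z$,
\begin{equation}\label{eq:mathieu}
w''=(8t^2\cosh2z+u)\,w .
\end{equation}
A dot denotes $\partial_u$, and $W(w_1,w_2)=w_1w_2'-w_1'w_2$. Put $u_*=-8t^2$, and let $\cL$ be the line $\re u=u_*$, oriented downwards. We need two kinds of solutions; see \cite{MW,Wa} for the classical facts about them.

The \emph{Floquet solutions} satisfy $w_\pm(z+i\pi)=e^{\pm i\pi\nu}w_\pm(z)$. The function $C(u)=\cos\pi\nu$ is entire, and $C=\cos\pi\sqrt u+O(|u|^{-1/2}e^{\pi|\im\sqrt u|})$. The zeros $u_0<u_1<\cdots$ of $1-C^2$ are the periodic and antiperiodic eigenvalues on the imaginary axis. They are simple, by Ince's theorem, and $u_*<u_n\le n^2+8t^2$. Away from them we normalize $w_+(0)=1$ and $w_-(z)=w_+(-z)$, and we put
$$\kappa=w_+'(0),\qquad w_+^2=\sum_{m\in\nu+\ZZ}c_me^{2mz}.$$
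Thus $W(w_-,w_+)=2\kappa$.

The \emph{recessive solution} is $\varphi\sim e^{-z/2}\exp(-2te^z)$, for $\re z\to+\infty$ and $|\im z|<3\pi/2$. It is entire in $u$. Put $a(w)=W(\varphi,w)/4t$. This is the coefficient of $e^{-z/2}\exp(2te^z)$ in $w$, and $a(\varphi(z\pm i\pi))=\mp i$. Define
$$a_\pm=a(w_\pm),\qquad e^\Theta=a_-/a_+,\qquad P(u)=-\varphi(0)\varphi'(0).$$

\begin{lem}\label{lem:P}
For $t\ge1$, $\log|P|\le c(|u|+t^2)$. For each fixed $t>0$, $P$ has no zeros in $\re u\ge u_*$, and there $|u|^{-1/2}\log|P|\to\infty$ as $u\to\infty$.
\end{lem}

\begin{proof}
In the variable $\zeta=e^z$, the function $\zeta^{1/2}\varphi$ is the Jost solution for the potential $4t^2+(u-\frac14)\zeta^{-2}+4t^2\zeta^{-4}$. Its Volterra equation gives the upper bound. For every $t$, it also shows that $P$ has order at most $1$ and is bounded below for real $u\ge1$.

The zeros of $P$ are the points $u_*-\lambda_n$, where the $\lambda_n>0$ are the eigenvalues of $-\partial_z^2+16t^2\sinh^2z$ on the real line. By Weyl's law the number $n(R)$ of these below $R$ is comparable to $\sqrt R\log R$. So $P=ce^{c'u}\prod(1+(u-u_*)/\lambda_n)$, and the lower bound forces $c'\ge0$. For $\re u\ge u_*$ this gives $|P(u)|\ge|P(u_*)|\,2^{n(|u-u_*|)/2}$.
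\end{proof}

We now drop $u$ from $F(u;x)$; a prime on $F$ denotes $\partial_x$.

\begin{lem}\label{lem:ident}
The following identities hold.
\begin{enumerate}
\item[(i)] $a_+a_-=\kappa/(4t\sin\pi\nu)$ and $\sinh\Theta=-P\sin\pi\nu/2t$.
\item[(ii)] $\sum mc_m^2=2\kappa^2\dot\nu$ and $\sum\e^{m-\nu}mc_m=\kappa$.
\item[(iii)] $F(\pm b)=c_b/(4\pi t\,a_\pm^2)$, if $b\in\nu+\ZZ$ and $|b|<\frac12$.
\item[(iv)] $F(0)=\frac2\pi\dot\nu\sin\pi\nu$ and $F'(0)=\frac2\pi\dot\Theta\sin\pi\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Applying $a$ to $w_\pm$ and to its translate by $i\pi$ gives
\begin{equation}\label{eq:conn}
w_\pm(z)=ia_\pm\bigl(e^{\pm i\pi\nu}\varphi(z)-\varphi(z-i\pi)\bigr).
\end{equation}
Taking the Wronskian gives the first formula. The second follows from it and from $4ta_\pm=\pm\kappa\varphi(0)-\varphi'(0)$.

(ii) We have $W(w_-,\dot w_+)'=w_+w_-$, and $W(w_-,\dot w_+)$ increases by $2\pi i\kappa\dot\nu$ over a period. So $w_+w_-$ has mean value $2\kappa\dot\nu$. Now $W(w_-^2,w_+^2)=4\kappa w_+w_-$, and the mean value of the left side is $4\sum mc_m^2$. For the second formula, evaluate $w_+w_+'$ at $0$ and at $i\pi/2$. At the latter point $W(w_-,w_+)=2e^{-i\pi\nu}w_+w_+'$.

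(iii) Let $\mathcal H$ be the boundary of $\{\re z>0,\ |\im z|<\pi/2\}$, run from $\infty-i\pi/2$ to $\infty+i\pi/2$. We claim that for two solutions $w_1,w_2$ and $\re x>-\frac12$,
\begin{equation}\label{eq:hankel}
\frac1{i\pi}\int_{\mathcal H}w_1w_2\,e^{-2xz}dz=4\pi t\,a(w_1)a(w_2)F(x).
\end{equation}
The integral converges because $w_1w_2=O(e^{-z})$ on $\mathcal H$. The product $\rho=w_1w_2$ satisfies $\rho'''=4V\rho'+2V'\rho$, where $V=8t^2\cosh2z+u$. Integrating by parts shows that the left side of \eqref{eq:hankel} solves $T^{t^2}_xF=uF$. In the half plane $\re\zeta\ge0$,
$$\rho=a(w_1)a(w_2)\zeta^{-1}e^{4t\zeta}+O(|\zeta|^{-2}|e^{4t\zeta}|)+O(|\zeta|^{-1}).$$
Move the contour to $\re\zeta=x/2t$ and use Hankel's formula. As $x\to+\infty$, the left side of \eqref{eq:hankel} is $(a(w_1)a(w_2)+o(1))\cdot2(4t)^{2x+1}/\Gamma(2x+2)$. Since $F_\infty(x)\sim2(4t)^{2x}/\pi\Gamma(2x+2)$, uniqueness in \eqref{eq:D} proves the claim.

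Now take $w_1=w_2=w_\pm$ and $x=\pm b$. The integrand is periodic, so the horizontal parts of $\mathcal H$ cancel, and we get (iii).

(iv) Take $w_1w_2=w_+w_-$, which is even and periodic. At $x=0$, \eqref{eq:hankel} and (i) give $F(0)$. Differentiating at $x=0$ gives
$$2\pi t\,a_+a_-F'(0)=-\int_{i\pi/2}^{\infty+i\pi/2}w_+w_-\,dz .$$
The function $G=\frac12\bigl(W(w_-,\dot w_+)+W(w_+,\dot w_-)\bigr)$ is an odd primitive of $w_+w_-$, so $G(i\pi/2)=i\pi\kappa\dot\nu$. The leading asymptotics of $\varphi$ do not depend on $u$. So \eqref{eq:conn} gives $G(\infty+i\pi/2)=i\pi\kappa\dot\nu-\kappa\dot\Theta$. Now use (i).
\end{proof}

\begin{prop}\label{prop:line}
For $f\in\cG$ and $b$ near $0$, we have $\ell(f)=\frac1{2\pi i}\int_{\cL}f\,\mathcal R\,du$, where
$$\mathcal R=\frac{\pi^2t}{2P}\cdot\frac{F(b)-F(-b)}{\sin\pi b}\Bigl(\frac1{C-\cos\pi b}-\frac\e{C+\cos\pi b}\Bigr).$$
At a point $u$ where $\nu\in b+\ZZ$, the residue of $\mathcal R$ is
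\begin{equation}\label{eq:weight}
\varrho=-\e^{\nu-b}\,\frac{\pi t\,(F(b)-F(-b))}{2P\,\dot\nu\,\sin^2\pi b}.
\end{equation}
\end{prop}

\begin{proof}
Formula \eqref{eq:weight} follows from $\dot C=-\pi\dot\nu\sin\pi\nu$. By lemma~\ref{lem:P} the integral converges, is holomorphic in $b$, and is continuous in $f$. So we may take $f$ to be a polynomial and $b$ small and positive.

Let $T$ act on a weighted $\ell^\infty$ space of sequences on $b+\ZZ$, which allows growth of a large fixed degree. It is a bounded perturbation of multiplication by $m^2$. Its resolvent is therefore compact, and is $O(1/n)$ on the circles $|u|=(n+\frac12)^2$. Put $v=f(T)1$. Then $f(u)(u-T)^{-1}1$ differs from $v/u+u^{-1}(u-T)^{-1}Tv$ by a polynomial in $u$. Hence $v$ is the limit of the sums of the residues of $f(u)(u-T)^{-1}1$ inside these circles.

By the eigenvalue equation, an eigenvector decays faster than exponentially. Write it as $(\e^{m-b}c_m)$. Then $\sum c_me^{2mz}$ solves the third order equation for $\rho$ above, with multiplier $e^{2\pi ib}\ne1$. So $\nu\in b+\ZZ$, for one choice of its sign, and the sum is a multiple of $w_+^2$. Conversely each such $u$ is an eigenvalue.

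The operator $T$ is symmetric for the form $\sum mv_mv'_m$. Also $\dot\nu\ne0$ inside a spectral band, so $\sum mc_m^2\ne0$ by lemma~\ref{lem:ident}(ii). Hence the eigenvalues are simple. The spectral projection of the sequence $1$, evaluated at $m=b$, is
$$c_b\,\frac{\sum\e^{m-b}mc_m}{\sum mc_m^2}=\e^{\nu-b}\frac{c_b}{2\kappa\dot\nu}.$$
By lemma~\ref{lem:ident}(i) and (iii), $F(b)-F(-b)=-c_bP\sin^2\pi b/\pi t\kappa$. So this number is $\varrho$, and $\ell(f)$ is the sum of the residues of $f\mathcal R$ to the right of $\cL$. By lemma~\ref{lem:P} we may close $\cL$ along the same circles.
\end{proof}

Now evaluate in cohomology. For $E\in H_I^*$ and $f\in\cG$ put
$$Z(E,f)=\int_{\N_g}E\cup\ell\Bigl(f\prod_iF(x_i)\Bigr).$$
Let $u_n(b)$ be the root of $C^2=\cos^2\pi b$ near $u_n$. It is holomorphic in $\beta=b^2$, with non-zero derivative.

\begin{cor}\label{cor:edges}
Summing in groups inside the circles $|u|=(n+\frac12)^2$,
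$$Z(E,f)=\sum_n\int_{\N_g}E\cup\Bigl(\varrho\,f\prod_iF(x_i)\Bigr)\Big|_{u=u_n(b)} .$$
At $u=u_n(b)$, the series $\varrho$, $F(0)$ and $F'(0)$ in $\beta$ are invertible.
\end{cor}

\begin{proof}
Integration over $\N_g$ takes a finite combination of Taylor coefficients in $(x,b)$. It turns the integrand of proposition~\ref{prop:line} into an element of $\cG$ divided by $P(1-C^2)^N$, for some $N$. Close the contour again. For the last statement, $F(0)=-2\dot C/\pi^2\ne0$ at $u_n$. There $F'(0)/F(0)=d\Theta/d\nu=\pm\pi P/2t\ne0$. Finally $\varrho$ at $b=0$ is a non-zero multiple of $F'(0)/\dot C$.
\end{proof}

\begin{prop}\label{prop:gen}
The $J_{v_n}$ of theorem~\ref{thm:rec} and their derivatives span $\mathcal Q$ over $\CC(q)$.
\end{prop}

\begin{proof}
Otherwise they span a proper differential submodule, so their values lie in a fixed proper subspace of $H_I^*$. Take $\e=1$. By Poincar\'e duality there is $E\ne0$ in $H_I^*$ with $Z(E,f)=0$ for all $t$ and all polynomials $f$, hence for all $f\in\cG$.

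Let $f$ be a polynomial times a high power of $(1-C^2)/(u-u_0)$. Only the term $n=0$ survives in corollary~\ref{cor:edges}. So $E$ is orthogonal to the $\CC[\beta]$-module generated by the classes $\prod_iF(u_0(b);x_i)$, $t>0$. By Nakayama's lemma, it suffices to show that these classes span $H_I^*/(\beta)$.

By \eqref{eq:power}, modulo $\beta$ they are non-zero multiples of $\exp(h_1\alpha+2h_3\gamma)$, where $\log F(u_0;x)=\sum h_lx^l$. For small $t$, the lowest Mathieu eigenvalue is $u_0=-8t^4+O(t^8)$, holomorphic in $t^4$. Solving \eqref{eq:D} to first order gives
$$D(u_0;x)=1+4t^4\Bigl(\frac2{x+1}+\frac1{(x+1)^2}-\frac1{(x+1)^3}\Bigr)+O(t^8).$$
Thus $h_1-2\log t$ is holomorphic at $t=0$, while $h_3=\text{const}+16t^4+\cdots$ is holomorphic and not constant. So $h_1$ and $h_3$ are algebraically independent. The span of the exponentials therefore contains every monomial in $\alpha$ and $\gamma$.
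\end{proof}

\section{Decay of flat sections}

\begin{prop}\label{prop:charge}
Let $E=\tau^{n_0}\iota^{n_1}\omega^{n_2}$ and $\e=(-1)^{n_0+n_1}$. Then
$$Z(\hG\hG^*E,f)=\mathrm{const}\cdot t\int_{\cL}f\,\Omega\,du,$$
where $\Omega$ is the coefficient of $p_1^{n_1}p_2^{n_2}$ in
$$\frac{\cos^{n_0}\pi\nu}{P\,\sin^g\pi\nu}\cdot\frac{\bigl(\dot\Theta+\dot\nu\,(p_1\pi\cos\pi\nu+p_2\sin^2\pi\nu)\bigr)^g}{\cosh(p_1\sin\pi\nu)+\coth\Theta\,\sinh(p_1\sin\pi\nu)} .$$
\end{prop}

\begin{proof}
Replace $\iota^{n_1}\omega^{n_2}$ by $\exp(p_1\iota+p_2\omega)$, and consider the $n$-th term of corollary~\ref{cor:edges}. Let $\Theta_0=\frac12\log(F(b)/F(-b))$, with the branch vanishing at $b=0$. By lemma~\ref{lem:ident}(iii), $\Theta_0\equiv\Theta$ modulo $\pi i$. By \eqref{eq:weight},
$$\varrho\,db=-\e^{\nu-b}\,\frac{\pi t\sqrt{F(b)F(-b)}\,\sinh\Theta_0}{P\sin^2\pi b}\,du .$$
Apply lemma~\ref{lem:gamma}, then \eqref{eq:prod} with $\Phi=F$, and then \eqref{eq:Z} with
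$$A=\Theta_0+p_1\sin\pi b,\qquad B=F'(0)/F(0)+p_1\pi\cos\pi b+p_2\sin^2\pi b .$$
Up to a constant depending only on $g$, the term equals
$$t\,\Res_{b=0}\ \e^{\nu-b}\,\frac{f\cos^{n_0}\pi b}{P\sin^{2g}\pi b}\,\bigl(F(0)B\bigr)^g\,\frac{\sinh\Theta_0}{\sinh A}\,du .$$
Replacing $b$ by $\nu$ in the sines and cosines multiplies the coefficient of $p_1^{n_1}p_2^{n_2}$ by $(-1)^{(\nu-b)(n_0+n_1)}$. This cancels $\e^{\nu-b}$. By lemma~\ref{lem:ident}(iv), we obtain a fixed multiple of $t\Res_{u=u_n}f\Omega\,du$.

It remains to sum these residues. The function $P(1-C^2)^g\,\Omega$ is a polynomial in $C$, $F(0)$, $F'(0)$ and $\sin\pi\nu\coth\Theta$. The last of these is single valued, and its square is $1-C^2+4t^2/P^2$. So the $u_n$ are the only poles of $\Omega$ to the right of $\cL$, and lemma~\ref{lem:P} allows us to close the contour.
\end{proof}

Call a function on $\cL$ \emph{tame} if it is bounded by a polynomial in $t$ and $|u|$ for $t\ge1$.

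\begin{lem}\label{lem:est}
The functions $\dot\nu$, $\dot\Theta$, $\coth\Theta$, $1/\sinh\Theta$ and $\cot\pi\nu$ are tame. For $l\ge1$ and every $N$,
$$\int_{\cL}|u|^N|\sin\pi\nu|^{-l}\,|du|\le e^{-8lt+o(t)}\qquad(t\to\infty).$$
\end{lem}

\begin{proof}
On the two axes, \eqref{eq:mathieu} reads
$$w''=(16t^2\sinh^2z+u-u_*)w,\qquad\partial_\sigma^2w=(16t^2\sin^2\sigma-u+u_*)w\quad(z=i\sigma).$$
At $u=u_*$ and for $t\ge1$, both energy forms on $[0,\infty)$ dominate $2c_0\int(|w'|^2+|w|^2)$, for some $c_0>0$. Recall that $\int(|w'|^2+|w|^2)\ge|w(0)|^2$.

Put $h=-\varphi'(0)/\varphi(0)$. Integration by parts gives $\re h\ge c_0$ on the half plane $\re(u-u_*)>-c_0$. Choose $w_+$ to decay as $\sigma\to+\infty$. In the same way $\re(-i\kappa)\ge c_0$ on $\re(u-u_*)<c_0$. At $u=u_*$, the numbers $h$ and $-i\kappa$ are minima of the two energies subject to $w(0)=1$, so they are $O(t^2)$. By the Schwarz lemma on half planes, $h^{\pm1}$ and $\kappa^{\pm1}$ are tame. Since $e^\Theta=(h-\kappa)/(h+\kappa)$, so are
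$$\frac1{\sinh\Theta}=\frac{\kappa^2-h^2}{2h\kappa}\qquad\text{and}\qquad\coth\Theta=-\frac{\kappa^2+h^2}{2h\kappa}.$$

On the strip $|\re(u-u_*)|<c_0$ the functions $\nu$ and $\Theta$ are holomorphic. Gronwall's inequality gives $\log|C|\le c(|u|+t^2)$. With lemmas~\ref{lem:P} and \ref{lem:ident}(i), this bounds $|\im\nu|$ and $|\re\Theta|$ by $c(|u|+t^2)$. The gradient estimate for harmonic functions shows that $\dot\nu$ and $\dot\Theta$ are tame.

The function $1-C^2$ has order $\frac12$, and $0<u_n-u_*\le n^2+16t^2$. Its Hadamard product gives, for $v$ real and every $N'$,
$$|\sin\pi\nu(u_*+iv)|\ge|\sin\pi\nu(u_*)|\,\Bigl(1+\frac{v^2}{(N'^2+16t^2)^2}\Bigr)^{N'/4}.$$
Finally, $C(u_*)$ is the value at $\sigma=\pi$ of the solution of $\partial_\sigma^2w=16t^2\sin^2\sigma\,w$ with $w(0)=1$, $\partial_\sigma w(0)=0$. It increases with the potential, so it exceeds a constant greater than $1$. Comparison with step functions below the potential gives
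$$\log C(u_*)\ge4t\int_0^\pi\sin\sigma\,d\sigma-o(t)=8t-o(t).$$
The remaining statements follow.
\end{proof}

To pass from $H_I^*$ to the whole cohomology we lower the genus once more.

\begin{lem}\label{lem:handle}
For $g\ge3$, the map $H^*(\N_{g-1})\to H^*(\N_g)$ which sends a polynomial in the generators to $\psi_g$ times the same polynomial carries $\alpha*_{-q}$ to $\alpha*_q$.
\end{lem}

\begin{proof}
Regard $\N_g$ as a space of flat connections. Let $Y$ be the locus where the holonomy around the curve belonging to $\psi_g$ is trivial. It is the unit sphere bundle of $\mathbb R\oplus\mathfrak{su}(\cE_p)$ over $\N_{g-1}$. It is dual to $\pm\psi_g$, and on it the generators from the two genera agree \cite{Th}. So, up to signs, our map is the correspondence defined by $[Y]$.

The submanifold $Y\subset\N_{g-1}^-\times\N_g$ is a simply connected Lagrangian, with Maslov numbers divisible by $4$. Its class $w_2$ is the pull-back of $\alpha\in H^2(\N_{g-1})$. So it is relatively spin for this background class, whose effect is to change $q$ to $-q$ on the first factor. A monotone Lagrangian satisfies $c_1*[Y]=m_0[Y]$, where $m_0$ counts discs of Maslov index two (Auroux, Kontsevich and Seidel; see \cite[section 2]{Sh}). Here $m_0=0$. Since $c_1=2(1\otimes\alpha-\alpha\otimes1)$, the quantum K\"unneth formula gives the lemma.
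\end{proof}

\begin{thm}\label{thm:decay}
Let $0\le k\le g-2$, $j\equiv k\pmod2$ and $A\in\hG e^{\pi ij\alpha}V_k$. Then $s_A$ has rate at most $-8(g-1-k)$ in the direction $j\pi/2$.
\end{thm}

\begin{proof}
By equivariance we may take $A=\hG e^{\pi ij\alpha}E$, with $E$ one of the classes \eqref{eq:span}.

Suppose first that $l=0$. Then $E^*=\pm E$. By theorem~\ref{thm:rec}, with $\e=(-1)^j=(-1)^{n_0+n_1}$,
$$\int_{\N_g}A^*\cup J_{v_n}(t^2e^{\pi ij})=\pm Z(\hG\hG^*E,u^n).$$
In proposition~\ref{prop:charge} substitute $1/P=-\sin\pi\nu/(2t\sinh\Theta)$. By lemma~\ref{lem:est}, $|\Omega|$ is at most a tame function times $|\sin\pi\nu|^{1-g+n_0+n_1+2n_2}$. The exponent is at most $-(g-1-k)\le-1$. Hence
$$|Z(\hG\hG^*E,u^n)|\le e^{-8(g-1-k)t+o(t)}.$$
This function of $t$ solves a linear differential equation with rational coefficients, so its derivatives obey the same bound. By proposition~\ref{prop:gen}, so does $\int A^*\cup J_v$ for every $v\in H_I^*$. By \eqref{eq:unit} this bounds $s_A$.

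Now let $l>0$, and note that $g-l\ge2$. Write $\hG_g$ for the Gamma class in genus $g$. By lemma~\ref{lem:gamma},
$$A=\psi_{g-l+1}\cdots\psi_g\cup A',\qquad A'=\hG_{g-l}\,e^{\pi ij\alpha}\,\tau^{n_0}\iota^{n_1}\omega^{n_2}.$$
By lemma~\ref{lem:handle}, multiplication by $\psi_{g-l+1}\cdots\psi_g$ carries $L_0((-1)^lq)$ in genus $g-l$ to $L_0(q)$ in genus $g$. So $L(t^2e^{\pi ij})A$ is the image of $L(t^2e^{\pi i(j-l)})\,e^{-\pi il\alpha}A'$. The first case, for $(g-l,k-l,j-l)$, gives the bound.
\end{proof}

\section{Stokes decomposition of $H^*(\N_g)$}

\begin{proof}[Proof of theorem~\ref{thm:main}]
By lemma~\ref{lem:blocks} and theorem~\ref{thm:decay}, the right side of the formula in the theorem is contained in the left side. The sum is direct by theorem~\ref{thm:known}(b), after twisting by a power of $\theta$. By theorem~\ref{thm:known}(a), both sides have dimension $\sum_{k'}\dim H^*(\Sym^{k'}\Sigma)$. So they are equal. The case $j=k=0$ is conjecture~\ref{conj:main}(a).

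For (b) we must move off the four axes. Recall the splitting theorem \cite{Wa}. For directions $\vartheta$ near any given one, the rate of a non-zero solution is the maximum of $-\re(\lambda e^{i\vartheta})$ over a fixed set of eigenvalues.

Let $s$ have rate $-\rho<0$ in the direction $j\pi/2$. We claim that its rate in the direction $j\pi/2+\eta$ is $-\rho\cos\eta$, for $|\eta|<\pi/2$. This is clear for small $\eta$, since the eigenvalues lie on the axes. Let $\eta_0$ be the first value beyond which it fails. The set of eigenvalues attached to $s$ near $\eta_0$ then contains one on the adjacent axis, whose rate $-\rho'|\sin\eta|$ equals $-\rho\cos\eta$ at $\eta_0$. But $-\rho'|\sin\eta|>-\rho\cos\eta$ for $|\eta|<|\eta_0|$. This contradiction proves the claim.

For $k\le g-2$, let $\cM_{j,k}$ be generated by the $\cD_{j,k'}$ with $k'\le k$, and let $\cM_j'$ be the largest of these categories (zero if there is none). Fix a small $\delta>0$ and let $j\in\{j_0,j_0+2\}$. In the direction $j\pi/2+\delta$, the negative rates in increasing order belong first to the $\lambda_{j,k}$ and then to the $\lambda_{j+1,k}$, each with $k$ increasing. By the claim and a count of dimensions, the corresponding steps of the Stokes filtration are the images under $\Psi\circ H$ of the admissible subcategories
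\begin{equation}\label{eq:chain}
\cM_{j,k}\quad(k\equiv j),\qquad\langle\cM_j',\cM_{j+1,k}\rangle\quad(k\equiv j+1).
\end{equation}

Put $\vartheta=(j_0+2)\pi/2+\delta$. The Poincar\'e pairing of $\Psi(a)(e^{\pi i}t)$ with $\Psi(a')(t)$ is constant. Up to a non-zero factor on each parity, it is the Euler form $\chi(a,a')$ \cite{GGI,SS}. Comparing rates and dimensions, we see that $\cS^\vartheta_{\le c}$ is the left orthogonal of $\cS^{\vartheta-\pi}_{<-c}$. Likewise $\cS^{\vartheta-\pi}_{\le-c}$ is the right orthogonal of $\cS^\vartheta_{<c}$.

So every step of the filtration in the direction $\vartheta$ has the form $\cS^\vartheta_{\le c}=\Psi(H(\cB_{\le c}))$. For $c<0$, the category $\cB_{\le c}$ is one of \eqref{eq:chain} with $j=j_0+2$. For $c\ge0$, it is the left orthogonal of one of \eqref{eq:chain} with $j=j_0$. These categories are nested, because
$$\langle\cM'_{j_0+2},\cM'_{j_0+3}\rangle\subset{}^\perp\langle\cM'_{j_0},\cM'_{j_0+1}\rangle .$$
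Define $\cA_\lambda=\cB_{\le c_\lambda}\cap\cB_{<c_\lambda}^\perp$. These categories form a semiorthogonal decomposition, and $\Psi(H(\cA_\lambda))=\cS^\vartheta_{\le c_\lambda}\cap\cS^{\vartheta-\pi}_{\le-c_\lambda}$. Each $\cA_\lambda$ is a mutation of the block of theorem~\ref{thm:known}(b) with the same $k$. For $\lambda=0$ this block is $D^b(\Sym^{g-1}\Sigma)$.
\end{proof}

\begin{ex}
To first order in $q$, the definition of $\ell$ gives
$$\ell(f)=f(b^2)-\frac{2q}b\bigl(f((b+1)^2)-f((b-1)^2)\bigr)+O(q^2).$$
Also $F(u;0)=\sin(\pi\sqrt u)/\pi\sqrt u+O(q^2)$. By theorem~\ref{thm:rec}, the quantum period $\ell(F(u;0)^{g-1})|_{b=0}$ is $1+4q+\cdots$ for $g=2$, and $1+O(q^2)$ for $g\ge3$. This agrees with the geometry: four lines pass through a general point of $\N_2$, and none does in higher genus.
\end{ex}

\begin{ex}
For $g=3$ the eigenvalues are $\pm16$, $\pm8i$ and $0$, with multiplicities $1$, $8$ and $30$. The section $\Psi(1)$ has rate $-16$ on the positive real axis. On the positive imaginary axis, the sections of negative rate are spanned by the images of the eight K\"unneth components of $\operatorname{ch}\cE$. The eigenvalue $0$ corresponds to $D^b(\Sym^2\Sigma)$.
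\end{ex}

\section{Conjecture}

Equation \eqref{eq:mathieu} is the periodic Toda chain with two particles. In view of \cite{NS}, we expect the following extension, which we do not prove.

\begin{conj}
Let $n$ and $d$ be coprime. For the moduli space of stable bundles of rank $n$ with fixed determinant of degree $d$, the function $J_1/\hG$ is a sum over the Floquet spectrum of the periodic Toda chain with $n$ particles, as in corollary~\ref{cor:edges}. Each term depends on the genus through the $(g-1)$-st power of a single function.
\end{conj}

Our argument starts from the embedding of \cite{DR} in a Grassmannian, which is special to rank two. A proof in higher rank would need another source for the difference equation of proposition~\ref{prop:diff}.

\end{document}
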